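# Non-uniqueness of complete Ricci flows, and the sharp curvature exponents for uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 6$ we construct a smooth complete metric that is the initial value of a continuum of smooth complete Ricci flows, pairwise non-isometric at every positive time. This disproves the general uniqueness conjecture for complete Ricci flows. The curvature of the examples can be made $O(t^{-2-\epsilon})$, or alternatively $O((1+d)^{2+\epsilon})$, where $d$ is the distance to a point. Conversely, we prove uniqueness in all dimensions when $|\mathrm{Rm}|\le Ct^{-2+\epsilon}(1+d)^2$. Both exponents are therefore sharp.

## 1. Introduction

A *complete Ricci flow* is a solution of $\partial_tg=-2\mathrm{Ric}$ that is smooth on $M\times[0,T]$, including $t=0$, and has complete time slices. Is such a flow determined by its initial metric? The best known results are of two kinds.

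**Uniqueness within a curvature class.** Shi [Sh] proved existence, and Chen–Zhu [CZ] uniqueness, for bounded curvature. Cai–Wang [CW] recently treated both questions, together with continuous dependence, without an injectivity radius bound. Kotschwar [K1, K2] allowed $|\mathrm{Rm}|\le Ct^{-\gamma}$ with $\gamma<1$. He also allowed quadratic spatial growth for flows uniformly equivalent to the initial metric. Lee [L] proved uniqueness under $|\mathrm{Rm}|\le C/t$.

**Uniqueness with no assumption on the flow.** Topping [T1] proved this on all surfaces. Chen [C] proved it in dimension three for initial metrics of bounded nonnegative curvature. Huang–Peng [HP] proved it for a short time, in every dimension, when the initial metric has lower bounds on Ricci curvature and injectivity radius.

Topping–Yin [TY] state uniqueness for arbitrary complete flows as an "audacious conjecture" and describe it as wide open. Known non-uniqueness results, such as [T2, AK], concern initial data that are singular or are attained in a weaker sense. We show that the conjecture is false.

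**Theorem A.** *Let $n\ge6$, and let $p,q>0$ satisfy $\frac1p+\frac1q<\frac12$. On $M=S^2\times\mathbb R^{n-2}$ there are complete Ricci flows $G^a(t)$, $t\in[0,T]$, indexed by $a\in[0,a_0]$ with $a_0>0$, such that:*

1. *all the initial metrics $G^a(0)$ are equal;*
2. *if $a\ne a'$ and $t>0$, then $(M,G^a(t))$ and $(M,G^{a'}(t))$ are not isometric;*
3. *for a fixed $o\in M$, each flow satisfies*
$$|\mathrm{Ric}|\le C/t,\qquad |\mathrm{Rm}|\le C\min\{t^{-p},(1+d_t(o,\cdot))^q\}.$$

**Theorem B.** *Let $g,\tilde g$ be complete Ricci flows on $M\times[0,T]$, with $M$ connected and of any dimension, and with $g(0)=\tilde g(0)$. Let $k>0$ be nonincreasing with $\int_0^Tk\,dt<\infty$. Suppose that each flow satisfies, with respect to its own distance,*
$$|\mathrm{Rm}|(x,t)\le k(t)^2\,(1+d_t(o,x))^2 .$$
*Then $g\equiv\tilde g$.*

Theorem B extends Lee's bound $C/t$ to $Ct^{-p}$ for every $p<2$. It also permits quadratic growth without any equivalence of metrics. In Theorem A, either $p$ or $q$ can be arbitrarily close to $2$, so both exponents are optimal for $n\ge6$. Theorem A also shows that $|\mathrm{Ric}|\le C/t$ does not imply uniqueness. We do not settle the conjecture in dimensions $3,4,5$, or the borderline bound $Ct^{-2}$.

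**Idea of the construction.** For a warped product $g+e^{2u}\gamma$ with Ricci-flat fibre, the Ricci flow equations do not depend on $\gamma$. We construct a solution over $\mathbb R^2$ whose smallest fibres have scale $t^{p/2}$ and lie within distance $t^{-b}$ of a base point. We then take $\gamma$ to be the Riemannian Schwarzschild metric, which is linearly unstable [GPY]. Near time $t$, the instability amplifies perturbations by $\exp(ct^{1-p})$. Moving a perturbation between small fibres costs only $\exp(Ct^{-b-p/2})$. When $b+1<p/2$, a perturbation can therefore enter from infinity at time zero.

**Conventions.** The constants $c,C>0$ may change from line to line, and $\asymp$ means comparable up to constants. The Lichnerowicz Laplacian is
$$\Delta_Lh=\Delta h+2\mathring Rh-\mathrm{Ric}\circ h-h\circ\mathrm{Ric},$$
with the sign convention $\mathring Rg=\mathrm{Ric}$. Along a Ricci flow, $\partial_t-\Delta_L=\nabla_t-\Delta-2\mathring R$, where $\nabla_th=\partial_th+\mathrm{Ric}\circ h+h\circ\mathrm{Ric}$ is compatible with the metric.

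We use the maximum principle for bounded subsolutions under bounded curvature. We also use the local Schauder, Harnack and mean value estimates. These are applied after pulling back by exponential maps, so they need no injectivity radius bound.

## 2. Perturbing a flow from time zero

Let $T\le1$, and let $G(t)$, $t\in[0,T]$, be a smooth family of complete metrics. Call a tensor *negligible* if it and each of its spatial covariant derivatives are $O(t^N)$, uniformly on $M$, for every $N$.

Put $E=\partial_tG+2\mathrm{Ric}_G$. For $\sigma\ge\frac12$, call $G$ *$\sigma$-tame* if $E$ and $\partial_tE$ are negligible and
$$|\nabla^j\mathrm{Rm}|\le C_jt^{-(2+j)\sigma},\qquad|\nabla^j\partial_tG|\le C_jt^{-1-j\sigma}\qquad(j\ge0).$$
In that case, for $s\le t$, the metrics $G(s)$ and $G(t)$ are comparable within a factor $s^{-C}$. Their connections differ by at most $Cs^{-C}$.

The Ricci–DeTurck equation for $\bar G=G+h$ is $\partial_t\bar G=-2\mathrm{Ric}_{\bar G}+\mathcal L_X\bar G$, where $X^k=\bar G^{ij}(\bar\Gamma^k_{ij}-\Gamma^k_{ij})$. It takes the form
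$$(\partial_t-\Delta_L)h=Q(h)-E.\tag{2.1}$$
Here $Q$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients smooth in $h$ (see [Sh] or [CW, §2]). Also,
$$X=\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h+h*\nabla h.\tag{2.2}$$

Let $r=ct^\sigma$ with $c$ small. Consider normal coordinate balls of $G(t)$ of radius $r$, over the time interval $[t-r^2,t]$. Rescale each such cylinder to unit size. Let $[h]_{j,t}$ be the supremum, over these cylinders, of the parabolic $C^{j+1/2}$ norms of the components of $h$. Interior Schauder estimates give
$$[h]_{2,t}\le C\sup_{t/2\le s\le t}\big(\|h(s)\|_\infty+s^{2\sigma}[(\partial_t-\Delta_L)h]_{0,s}\big).\tag{2.3}$$
If $[h]_{2,t}$ and $[h']_{2,t}$ are at most a small constant $\epsilon_1$, then
$$t^{2\sigma}[Q(h)-Q(h')]_{0,t}\le C([h]_{2,t}+[h']_{2,t})[h-h']_{2,t}.\tag{2.4}$$

For $0<s\le t$, let $U(t,s)$ be the solution operator of $\partial_th=\Delta_Lh$ on bounded continuous tensors, with the supremum norm. Put $\mathcal SF(t)=\int_0^tU(t,s)F(s)\,ds$. As in [KL, CW], we solve (2.1) by contraction, here with a weight in time.

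**Lemma 2.1.** *Let $\mu>0$ be nondecreasing on $(0,T]$, and suppose that*
$$\|U(t,s)\|\le\Lambda(s)\frac{\mu(t)}{\mu(s)},\qquad \omega(t):=\mu(t)+\int_0^t\Lambda(s)s^{-2\sigma}\mu(s)\,ds<\infty .$$
*Set $\|h\|_\mu=\sup_t[h]_{2,t}/\mu(t)$. There is $\epsilon>0$, depending only on the tameness constants and an upper bound for $\omega(T)$, with the following property. If $\|h_0\|_\mu\le\epsilon$, then $h=h_0+\mathcal SQ(h)$ has a unique solution with $\|h\|_\mu\le2\epsilon$. It satisfies $[h-h_0]_{2,t}\le C\omega(t)\mu(t)$.*

*Proof.* Suppose $s^{2\sigma}[F]_{0,s}\le\mu(s)^2$ for all $s$. Integration gives $\|\mathcal SF(t)\|_\infty\le C\omega(t)\mu(t)$. Since $\omega$ and $\mu$ are nondecreasing, (2.3) gives
$$[\mathcal SF]_{2,t}\le C\omega(t)\mu(t).\tag{2.5}$$
By (2.4) and (2.5), $\mathcal SQ$ has Lipschitz constant at most $C\omega(T)\epsilon$ on the ball of radius $2\epsilon$. The contraction principle gives $h$, and (2.5) gives the last estimate. ∎

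**Lemma 2.2.** *Suppose $h$ solves (2.1) for $t>0$, with $[h]_{2,t}\le\epsilon_1$ and $[h]_{2,t}=O(t^N)$ for all $N$. Then $h$ is negligible. The field $-X$ generates diffeomorphisms $\Phi_t$ with $\Phi_0=\mathrm{id}$, and $\Phi_t^*\bar G(t)$ is a complete Ricci flow starting at $G(0)$. Moreover, $d_{G(t)}(x,\Phi_t(x))\le C$ and*
$$e^{-I(t)}\bar G(t)\le\Phi_t^*\bar G(t)\le e^{I(t)}\bar G(t),\qquad I(t)=C\int_0^ts^{-C}\sup_M(|X|+|\nabla X|)(s)\,ds.\tag{2.6}$$

*Proof.* Schauder bootstrapping bounds each spatial derivative of $h$ by a power of $1/t$. Interpolation then shows that $h$ is negligible. On compact sets, $G$ is smooth up to $t=0$, so (2.1) shows that all space-time derivatives of $h$ tend to zero there. Thus $h$ and $X$ extend smoothly by zero to $t=0$.

Since $X$ is negligible, $|X(s)|_{G(t)}\le C$ for $s\le t$. Taking $t=T$ and using completeness gives the diffeomorphisms. The same bound controls their displacement. DeTurck's computation shows that $\Phi_t^*\bar G(t)$ is a Ricci flow. Finally, (2.6) follows by integrating $\partial_s\Phi_s^*\bar G(t)=-\Phi_s^*\mathcal L_{X(s)}\bar G(t)$ over $s\in[0,t]$. ∎

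## 3. A flow with rapidly expanding fibres

Let $g$ be a metric on $\mathbb R^2$ with Gauss curvature $K$, and let $\gamma$ be any Ricci-flat four-dimensional metric. Then $g+e^{2u}\gamma$ is a Ricci flow exactly when
$$\partial_tg=-2Kg+8(\nabla^2u+du\otimes du),\qquad\partial_tu=\Delta_gu+4|\nabla u|^2.\tag{3.1}$$
In this section we use the flat fibre and write $\hat G=g+e^{2u}g_{\mathbb R^4}$.

### 3.1. A self-similar model

**Lemma 3.1.** *For each $\alpha\ge1$ there are a smooth metric $g_*=v(\rho)^{-2}d\rho^2+\rho^2d\theta^2$ on $\mathbb R^2$ and smooth radial functions $f,u_*$ such that*
$$\nabla^2f=(K+\tfrac12)g_*-4\,du_*\otimes du_*,\qquad\Delta u_*+\langle\nabla f,\nabla u_*\rangle=\alpha.\tag{3.2}$$
*They satisfy $c\le v\le1$, $|\nabla f|\le C\rho$, $K(0)>2\alpha$, and*
$$u_*=\alpha\log(1+\rho^2)+O(1),\qquad|(\rho\partial_\rho)^jv|+|(\rho\partial_\rho)^ju_*|\le C_j\quad(j\ge1).$$

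*Proof.* We use $f\ge0$ as the independent variable. With $v=y+e^{-f}$, consider
$$y_f=\frac1{2w}-y,\qquad A_f=\frac{2v}w,\qquad w_f=-\frac{16\alpha^2y^2}{wA^2},\tag{3.3}$$
where $y(0)=A(0)=0$ and $w(0)=w_0:=32\alpha^2$.

*Local existence.* Let $w$ be holomorphic on a small disc about $0$, with $|w-w_0|\le1$. The first two equations determine $y$ and $A$. The quotients $y/f$ and $A/f$ are bounded and depend on $w$ in a Lipschitz way, and $A/f$ is bounded away from zero. The integrated third equation is therefore a contraction on a small enough disc. This gives a real analytic solution near $0$.

*Global existence.* While $w>0$, it is nonincreasing. Put $\chi=1-e^{-f}$. The formula
$$y(f)=\int_0^f\frac{e^{-\xi}}{2w(f-\xi)}\,d\xi\tag{3.4}$$
gives $\chi/(2w_0)\le y\le\chi/(2w)$. Hence
$$A\ge\frac{2\chi}{w_0}+\frac{f-\chi}{w_0^2}\ge\frac\chi{w_0}\Big(1+\frac f{w_0}\Big),\qquad (w^4)_f\ge-\frac{16\alpha^2w_0^2}{(1+f/w_0)^2}.$$
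Thus $w^4\ge w_0^4-16\alpha^2w_0^3=w_0^4/2$. The solution exists for all $f\ge0$, with $c\le v\le1$ and $A_f\asymp1$.

*The equations.* Set $\rho=\sqrt A$ and $du_*/df=2\alpha y/(wA)$. Then $f,v,u_*$ are smooth functions of $\rho^2$, and $v(0)=1$. So all the data are smooth at the origin. Let primes denote derivatives in radial arclength. Then
$$\rho'=v,\quad f'=w\rho,\quad u_*'=\frac{2\alpha y}\rho,\quad y'=\rho(\tfrac12-wy),\quad v'=\rho(\tfrac12-wv),\quad \rho w'=-4u_*'^2.$$
It follows that $K=wv-\frac12$, and that
$$f'\rho'/\rho=wv,\qquad f''=wv-4u_*'^2,\qquad u_*''+(\rho'/\rho+f')u_*'=\alpha.$$
These identities are (3.2). Also $K(0)=w_0-\frac12>2\alpha$.

*Asymptotics.* Suppose $|\partial_f^iw|\le Cf^{-i}$ for $f\ge1$ and $i\le j$. By (3.4), the same bounds hold for $y$, and then for $v$ and $A/f$. The last equation in (3.3) gives the bound for $\partial_f^{j+1}w$. By induction these bounds hold to all orders. The stated estimates follow from $A_f\asymp1$ and $\rho\partial_\rho u_*=2\alpha(1-e^{-f}/v)$. ∎

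Let $\varphi_t$ be the flow of $-t^{-1}\nabla(f-4u_*)$ with $\varphi_1=\mathrm{id}$. It exists for all $t>0$, since the field grows at most linearly. By (3.2), the pair
$$(t\varphi_t^*g_*,\ u_*\circ\varphi_t+\alpha\log t)$$
solves (3.1).

Given $s\in(0,1]$, shift time by $s$ and apply a fixed radial diffeomorphism. This produces a solution $(g_s,u_s)$ on $\mathbb R^2\times[0,1]$ with initial data
$$v(|x|/\sqrt s)^{-2}d|x|^2+|x|^2d\theta^2,\qquad u_*(|x|/\sqrt s)+\alpha\log s.$$
Let $\ell=|\partial_\theta|_{g_s(t)}$. By Lemma 3.1, the warped product has curvature at most $C/(s+t+\ell^2)$. Hence $|\partial_t\ell^2|\le C$, and
$$s+t+\ell^2\asymp\Theta:=s+t+|x|^2.$$
Lemma 3.1 now gives, uniformly in $s$,
$$|\nabla^jK|+|\nabla^{j+2}u_s|\le C_j\Theta^{-1-j/2},\qquad|\nabla u_s|^2\le C/\Theta,\qquad u_s=\alpha\log\Theta+O(1).\tag{3.5}$$
In particular, on $\frac12\le|x|\le5$ the metrics $g_s$ are uniformly equivalent to the Euclidean metric. All coordinate space-time derivatives of $(g_s,u_s)$ are uniformly bounded there. The disc $|x|\le5$ has uniformly bounded diameter.

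### 3.2. Gluing infinitely many models

Fix $p,q$ as in Theorem A. Gluing in expanders at small scales is an idea used in [GS].

**Proposition 3.2.** *There are $T\in(0,1]$, a number $b>0$ with $b+1<p/2$, and a smooth complete solution $(g,u)$ of (3.1) on $\mathbb R^2\times[0,T]$ with the following properties. Here $\varrho=1+d_{g(t)}(0,\cdot)$.*

- **(B1)** *$|\nabla^jK|+|\nabla^{j+2}u|\le C_jt^{-1-j/2}$ and $|\nabla u|^2\le C/t$.*
- **(B2)** *$\sup e^{-2u(\cdot,t)}\asymp t^{-p}$.*
- **(B3)** *$e^{-2u}\le C$ wherever $\varrho\ge t^{-b}$.*
- **(B4)** *$|\mathrm{Rm}_{\hat G}|+e^{-2u}\le C\varrho^q$.*
- **(B5)** *Over some point $x_1$, the initial Ricci tensor is positive on the base and negative on the fibre.*

*Proof.* Put $m=p/q$, so that $m+1<p/2$. Choose $\alpha>p$ so large that $b:=2\alpha m/(2\alpha-p)$ satisfies $b+1<p/2$. Put $\nu=\alpha/b$, so that $2m\nu=2\alpha-p$.

For $k\ge1$, let $s_k=2^{-k}$ and $x_k=(Ls_k^{-m},0)$. Let $D_k(r)$ be the Euclidean disc of radius $r$ about $x_k$. Choose $L$ so that the discs $D_k(6)$ are disjoint. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

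*Initial data.* On $D_k(4)$, use the initial value of the model $(g_{s_k},\,u_{s_k}+\nu\log\langle x_k\rangle)$, centred at $x_k$. Outside the discs $D_k(5)$, use $(g_{\mathbb R^2},\nu\log\langle x\rangle)$. Interpolate with a fixed cutoff function.

*An approximate solution.* Define auxiliary data by changing the above data inside each $D_k(1)$, interpolating back to $(g_{\mathbb R^2},\nu\log\langle x\rangle)$ on $D_k(\frac12)$. The resulting warped product is complete, and its curvature and all curvature derivatives are bounded. Shi's solution keeps such bounds for a short time. By [CZ] it is invariant under the Euclidean group of $\mathbb R^4$, so it is a warped product.

Use the model flow on $D_k(2)$ and Shi's flow outside the discs $D_k(3)$. Interpolate the pairs $(g,u)$ on the remaining annuli.

Near each annulus, the two flows have the same initial data. By (3.1), they have the same Taylor series in $t$. After subtracting $\nu\log\langle x_k\rangle$ from $u$, all their derivatives are bounded independently of $k$. Their difference, with all its derivatives, is therefore $O(t^N)$ for every $N$, uniformly in $k$. By (3.5), the glued family $\hat G_{\rm app}$ is $\frac12$-tame.

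*Properties of the glued family.* Outside the discs $D_k(2)$, its base metric is uniformly equivalent to the Euclidean one. These discs are separated and have bounded diameter. So the metric is complete, and $\varrho\asymp\langle x\rangle$. Furthermore,
$$e^{-2u}\asymp\begin{cases}\langle x\rangle^{-2\nu}(s_k+t+|x-x_k|^2)^{-2\alpha}&\text{on }D_k(5),\\ \langle x\rangle^{-2\nu}&\text{elsewhere.}\end{cases}$$
The maximum over $D_k(5)$ is comparable to
$$s_k^{2\alpha-p}(s_k+t)^{-2\alpha}\le(s_k+t)^{-p}.$$
Choosing $s_k\asymp t$ gives (B2). Property (B4) follows from $s_k^{-p}\asymp\langle x_k\rangle^q$ and (3.5). Property (B3) follows from $e^{-2u}\le C\langle x\rangle^{-2\nu}t^{-2\alpha}$, and (B1) follows from (3.5). At $x_1$, the initial Ricci eigenvalues are $(K_{g_*}(0)-2\alpha)/s_1$ and $-\alpha/s_1$. This gives (B5).

*Correction to an exact solution.* The maximum principle gives $\|U(t,s)\|\le(t/s)^N$ for all large $N$. Apply Lemma 2.1 with $\mu=t^N$, $\Lambda=1$ and $h_0=-\mathcal SE$. Here $\omega\le2t^N$, so (2.5) makes $\|h_0\|_\mu$ small once $T$ is small.

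We obtain $h=\mathcal S(Q(h)-E)$. Repeated use of (2.4) and (2.5) improves $[h]_{2,t}=O(t^N)$ to $O(t^{2N})$, then $O(t^{4N})$, and so on. Thus Lemma 2.2 applies.

By uniqueness of the fixed point, $h$ is invariant under the Euclidean group. Hence $\hat G_{\rm app}+h$ is a warped product, and $\Phi_t$ acts only on the base. Properties (B1)–(B5) survive, because $h$ is negligible and $\Phi_t$ has bounded displacement. ∎

## 4. A scalar solution with zero initial data

Fix the solution from Proposition 3.2 and a number $\lambda>0$. Put
$$\Delta_u=\Delta_g+4\langle\nabla u,\nabla\,\cdot\,\rangle,\qquad\Omega(t)=\{\varrho\le t^{-b}\},\qquad\beta=b+\tfrac p2<p-1.$$
The operator $\Delta_u$ is the Laplacian of $\hat G$ on functions of the base.

By (B3), we can choose $C_0$ so that $W:=\lambda e^{-2u}-C_0$ is nonpositive outside $\Omega(t)$. By (B2), $|W|\le Ct^{-p}$, and $\sup W(\cdot,t)\ge ct^{-p}$ for small $t$. Since $\partial_tu=\Delta_uu$,
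$$(\partial_t-\Delta_u)W=-4\lambda e^{-2u}|\nabla u|^2\le0.\tag{4.1}$$
Let $P(t,s)$ be the solution operator, on bounded functions, of
$$\partial_t\zeta=\Delta_u\zeta+W\zeta.\tag{4.2}$$

**Lemma 4.1.** *There is $t_0\in(0,T/2]$ with the following property. Let $s\le t_0$, $x\in\Omega(s)$ and $s_+=s+s^{p/2-b}$. Let $\zeta\ge0$ be a bounded solution of (4.2) on $[s/2,T]$, where the potential may be replaced by zero during part of $[s/2,s]$. Then, with $\delta=e^{-Cs^{-\beta}}\zeta(x,s)$,*
$$\zeta(\cdot,t)\ge\delta W_+(\cdot,t)\quad(t\ge s_+),\qquad\sup\zeta(\cdot,2s)\ge e^{cs^{1-p}}\zeta(x,s).\tag{4.3}$$

*Proof.* For small $s$ we have $s_+\le3s/2$. The metrics on $[s/2,2s]$ are uniformly equivalent, so each $x'\in\Omega(s_+)$ lies within distance $Cs^{-b}$ of $x$.

Divide a minimizing geodesic from $x$ to $x'$, and also the interval $[s,s_+]$, into $\lceil C's^{-\beta}\rceil$ equal parts. Each time step is comparable to $s^p$. For large $C'$, each space step is at most the square root of the time step. At this scale the equation has uniformly controlled coefficients, so Harnack's inequality loses a fixed factor at each step. Therefore $\zeta(x',s_+)\ge e^{-Cs^{-\beta}}\zeta(x,s)$. After increasing $C$, we get $\zeta\ge\delta W_+$ everywhere at time $s_+$.

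For any $\kappa\ge0$, (4.1) shows that $e^{\kappa(t-s_+)}(W-\kappa)_+$ is a subsolution of (4.2). Hence
$$\zeta\ge\delta e^{\kappa(t-s_+)}(W-\kappa)_+\qquad(t\ge s_+).$$
Take $\kappa=0$ for the first assertion. For the second, take $\kappa=\frac12\sup W(\cdot,2s)\ge cs^{-p}$ and use $\beta<p-1$. ∎

The next proposition gives a solution that vanishes at $t=0$, yet grows almost as fast as any solution can.

**Proposition 4.2.** *Equation (4.2) has a solution $\zeta\ge0$ on $\mathbb R^2\times(0,T]$ such that $\mu(t):=\sup_{\mathbb R^2\times(0,t]}\zeta$ satisfies*
$$0<\mu(t)\le Ce^{-ct^{1-p}},\qquad P(t,s)1\le e^{Cs^{-\beta}}\frac{\mu(t)}{\mu(s)}\quad(s\le t).\tag{4.4}$$
*There are arbitrarily small times $t$ with $\sup\zeta(\cdot,t)=\mu(t)$.*

*Proof.* Take $\tau_j\downarrow0$. Set $\zeta_j=P(t,\tau_j)1$ for $t\ge\tau_j$, and $\zeta_j=1$ at earlier times. Let $\mu_j$ be its running supremum.

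Let $\tau_j\le t\le t_0$. Since $W\le0$ outside $\Omega$, the maximum principle gives $\mu_j(t)=\zeta_j(x,s)$ for some $s\in[\tau_j,t]$ and $x\in\Omega(s)$. The second inequality in (4.3) then yields
$$s>t/2,\qquad\mu_j(2t)\ge e^{ct^{1-p}}\mu_j(t).$$

The functions $\zeta_j/\mu_j(t_0)$ are uniformly bounded on $\mathbb R^2\times(0,T]$. They are at most $e^{-ct^{1-p}}$ for $\tau_j\le t\le t_0/2$. Each takes the value $1$ in the fixed compact set
$$\{(x,s):t_0/2\le s\le t_0,\ x\in\Omega(s)\}.$$
A subsequence therefore converges locally smoothly to a nonzero solution $\zeta$ with the required decay. Forward uniqueness from positive times gives $\mu(t)>0$ for all $t>0$.

Now let $s\le t_0$. Since $\mu(t)\to0$ as $t\to0$, the same maximum principle argument gives
$$\mu(s)=\zeta(x,s')\quad\text{for some }s'\in(s/2,s],\ x\in\Omega(s').$$
This proves the last assertion.

It remains to bound $P(t,s)1$. Since $W\ge-C_0$, we have $P(s,s')1\ge e^{-C_0}$, so $P(t,s)1\le e^{C_0}P(t,s')1$. For $t\le s'_+$,
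$$P(t,s')1\le\exp\big(Cs^{-p}s^{p/2-b}\big)=e^{Cs^{-\beta}}.$$
For $t\ge s'_+$, Lemma 4.1 gives $\zeta\ge\delta W_+$ with $\delta=e^{-Cs^{-\beta}}\mu(s)$. Consequently
$$(\partial_t-\Delta_u-W)\big(1+(t-s'_+)\zeta/\delta\big)=\zeta/\delta-W\ge0,$$
and so $P(t,s'_+)1\le1+\mu(t)/\delta$. Combining these bounds proves (4.4) for $s\le t_0$. For $s>t_0$ it is immediate, since $W$ is bounded there and $\mu$ is nondecreasing. ∎

## 5. The Schwarzschild fibre

### 5.1. The unstable mode

On $N=\mathbb R^2\times S^2$, let
$$\gamma=(1-1/r)\,d\tau^2+(1-1/r)^{-1}dr^2+r^2g_{S^2},\qquad r\ge1,\quad\tau\in\mathbb R/4\pi\mathbb Z.$$
This metric is complete and Ricci-flat. It has positive injectivity radius and bounded curvature derivatives, and its curvature tends to zero at infinity.

Its instability was discovered in [GPY]; here is a direct verification. Let $J=\mathrm{diag}(1,1,-1,-1)$ in the orthonormal frame adapted to $(\tau,r,S^2)$. The $(\tau,r)$-plane and the $S^2$-plane have curvature $r^{-3}$. The four mixed planes have curvature $-\frac12r^{-3}$. Hence $\langle\mathring RJ,J\rangle=8r^{-3}$.

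Writing $D$ for the connection of $\gamma$, we also have $|DJ|^2=16(1-1/r)r^{-2}$. For $\phi=r^{-2}J$, the integral $\int_N|D\phi|^2-2\langle\mathring R\phi,\phi\rangle$ is thus a positive multiple of
$$\int_1^\infty\big[4(r-1)r^{-5}+4(1-2/r)r^{-4}\big]dr=-\tfrac13 .$$
Therefore
$$\lambda:=\sup_{\|\phi\|_{L^2}=1}\int_N2\langle\mathring R\phi,\phi\rangle-|D\phi|^2>0.\tag{5.1}$$

Since the curvature decays, $\mathring R$ is a relatively compact perturbation of the rough Laplacian. So $\lambda$ is an eigenvalue: $\Delta_L\psi=\lambda\psi$ for some nonzero $\psi\in W^{1,2}$. Elliptic estimates show that $\psi$ is bounded, and we normalize $\sup|\psi|=1$.

On a Ricci-flat manifold, trace and divergence intertwine $\Delta_L$ with the rough Laplacian, which has no positive $L^2$ eigenvalue. Hence $\operatorname{tr}\psi=0$ and $\operatorname{div}\psi=0$.

### 5.2. The linearized flow

Use this $\lambda$ in Section 4, and put
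$$G=g+e^{2u}\gamma\qquad\text{on }M=\mathbb R^2\times N.$$
By (3.1), $G$ is a complete Ricci flow.

Identify $(TM,G)$ isometrically with $(TM,g+\gamma)$ by rescaling vertical vectors. Horizontal covariant derivatives then become those of the product. If $e_i$ is a $\gamma$-orthonormal frame, differentiation along $e^{-u}e_i$ becomes
$$e^{-u}D_i+A_i,\qquad A_i=e_i\otimes\nabla u-\nabla u\otimes e_i.\tag{5.2}$$
The curvature becomes
$$\mathrm{Rm}_G=e^{-2u}\mathrm{Rm}_\gamma+\mathrm{Rm}_{\hat G}.\tag{5.3}$$
By (B1) and (B2), $G$ is $\frac p2$-tame and $|\mathrm{Ric}_G|\le C/t$.

**Lemma 5.1.** *The tensor $H=e^{C_0t}\zeta\,e^{2u}\psi$ is trace-free and divergence-free for $G$. It satisfies $\partial_tH=\Delta_LH$ and $[H]_{2,t}\le C\mu(t)$.*

*Proof.* Under the identification above, $H=Z\psi$ with $Z=e^{C_0t}\zeta$, and $\nabla_tH=(\partial_tZ)\psi$. Since $\psi$ is trace-free and divergence-free,
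$$\sum_i[A_i,D_i\psi]=0,\qquad\sum_i[A_i,[A_i,\psi]]=-2|\nabla u|^2\psi,\qquad\mathring R_{\hat G}\psi=|\nabla u|^2\psi.$$
The terms in $|\nabla u|^2$ cancel, leaving
$$(\nabla_t-\Delta-2\mathring R)H=(\partial_tZ-\Delta_uZ-\lambda e^{-2u}Z)\psi=0.$$
Also $\operatorname{div}H=Z\big(e^{-u}\operatorname{div}\psi-(\operatorname{tr}\psi)\nabla u\big)=0$. The norm bound follows from (2.3). ∎

To control the nonlinear terms, we need to know that no tensor solution grows much faster than $H$.

**Proposition 5.2.** *For the flow $G$, we have $\|U(t,s)\|\le e^{Cs^{-\beta}}\mu(t)/\mu(s)$.*

*Proof.* Let $h$ be a bounded solution on $[s,T]$ with $|h(s)|\le1$. Fix $y_0\in N$, and put $\eta=s^{p/2}$ and $\chi=e^{-\eta d_\gamma(y_0,\cdot)}$. Define functions on the base by
$$z^2=\int_N|h|^2\chi^2,\qquad Y^2=\int_N|Dh|^2\chi^2,\qquad\mathcal I=2\int_N\langle\mathring R_\gamma h,h\rangle\chi^2,$$
using the volume form of $\gamma$. Bishop's inequality gives $z(\cdot,s)\le C\eta^{-2}$.

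Integrate the identity
$$\tfrac12(\partial_t-\Delta)|h|^2=-|\nabla h|^2+2\langle\mathring Rh,h\rangle$$
against $\chi^2$. On functions, $\Delta=\Delta_u+e^{-2u}\Delta_\gamma$. Integrating $\Delta_\gamma$ by parts costs at most $2\eta e^{-2u}Yz$. The integral of the horizontal part of $|\nabla h|^2$ dominates $|\nabla z|^2$. Using (5.2), (5.3) and $\eta e^{-u}\le C$, we obtain
$$z(\partial_t-\Delta_u)z\le e^{-2u}(\mathcal I-Y^2)+Ce^{-u}t^{-1/2}Yz+Ct^{-1}z^2.\tag{5.4}$$
As usual, zeros of $z$ are handled by considering $(z^2+\epsilon)^{1/2}$.

Bounded curvature of $\gamma$ gives $\mathcal I\le Cz^2$. Applying (5.1) to the vertical part of $\chi h$ gives $\mathcal I\le\lambda z^2+(Y+\eta z)^2$. Combine these with weights $\vartheta$ and $1-\vartheta$:
$$\mathcal I-Y^2\le(\lambda+C\vartheta+\eta^2)z^2-\vartheta Y^2+2\eta Yz.$$
Insert this into (5.4) and absorb the terms containing $Y$. With $\vartheta=t^{(p-1)/2}$, we get
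$$(\partial_t-\Delta_u)z\le\Big(\lambda e^{-2u}+C\vartheta t^{-p}+\frac C{\vartheta t}\Big)z\le\big(W+Ct^{-(p+1)/2}\big)z.$$
Since $(p-1)/2<\beta$, comparison and (4.4) give
$$z(\cdot,t)\le e^{Cs^{-\beta}}\mu(t)/\mu(s),\tag{5.5}$$
uniformly in $y_0$.

It remains to pass to a pointwise bound. Put $r=cs^{p/2}$ with $c$ small. For $t\le s+r^2$, the maximum principle gives $|h|\le C$.

Suppose next that $t>s+r^2$ and $u(x,t)\le0$. Apply the mean value inequality at scale $r$ to $(\partial_t-\Delta)|h|^2\le Cs^{-p}|h|^2$. The relevant fibre ball has $\gamma$-radius $re^{-u}$, which lies between $r$ and the injectivity radius of $N$. Hence
$$|h|^2(x,y_0,t)\le Cr^{-4}\sup_{\mathbb R^2\times[s,t]}z^2.$$

Finally, on $\{u>0\}$ we have $|\mathrm{Rm}_G|\le C/t$. There $(s/t)^C|h|$ is a subsolution of the heat equation. The bound on $\{u\le0\}$ therefore extends to all of $M$, at the cost of a factor $s^{-C}$. All powers of $1/s$ are absorbed by the exponential in (5.5). ∎

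## 6. Proof of Theorem A

First let $n=6$, so that $M=\mathbb R^2\times N\cong S^2\times\mathbb R^4$.

**Construction.** Apply Lemma 2.1 to $G$, with $E=0$, $\Lambda(s)=e^{Cs^{-\beta}}$, and $\mu$ from Proposition 4.2. Since $\beta<p-1$, (4.4) shows that $\omega(t)$ is finite and is $O(t^j)$ for every $j$.

For small $a_0$ and $a\in[0,a_0]$, take $h_0=aH$. We obtain a solution $h_a$ of (2.1) with
$$[h_a]_{2,t}\le C\mu(t),\qquad[h_a-aH]_{2,t}\le C\omega(t)\mu(t).$$
Lemma 2.2 produces a complete Ricci flow $G^a$ with $G^a(0)=G(0)$. This proves (1).

The bounds in (3) hold for $G$ by (5.3), (B1), (B2) and (B4). They pass to $G^a$ because $h_a$ is negligible and the diffeomorphisms have bounded displacement.

**The flows are distinct.** Since $H$ is trace-free and divergence-free, it does not contribute to the linear part of (2.2). Thus the DeTurck field of $h_a$ satisfies
$$|X|+|\nabla X|\le Ct^{-p}\omega(t)\mu(t).$$
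So $I(t)=o(\mu(t))$ in (2.6), and
$$\sup_M|G^a(t)-G(t)-aH(t)|_{G(t)}=o(\mu(t)).$$
Choose times $t_i\to0$ as in the last assertion of Proposition 4.2. Then
$$\lim_{i\to\infty}\ \mu(t_i)^{-1}\sup_M|G^a(t_i)-G(t_i)|_{G(t_i)}=a.\tag{6.1}$$
In particular, different values of $a$ give different flows.

**The time slices are not isometric.** We first show that every isometry $F$ of $G(0)$ preserves $G(t)$.

At every point, the vertical space lies in an eigenspace of $\mathrm{Ric}$. Over $x_1$, by (B5), there are exactly four negative and two positive eigenvalues. So $dF$ maps the vertical spaces over $x_1$ to vertical spaces, and hence the horizontal spaces there to horizontal spaces.

Each slice $\mathbb R^2\times\{y\}$ is the exponential image of the horizontal space at $(x_1,y)$. Thus $F$ preserves the horizontal foliation, and therefore also the vertical one. So $F=F_1\times F_2$.

The map $F_2$ is a homothety of $\gamma$. It is an isometry because $0<\sup|\mathrm{Rm}_\gamma|<\infty$. Hence $F_1$ preserves $(g,u)$ at time zero. Since $|\mathrm{Rm}_{\hat G}|\le C/t$, Theorem B (or [L]) shows that $F_1$ preserves $(g,u)$ at all times. Therefore $F^*G(t)=G(t)$.

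Now suppose $F^*G^a(t_*)=G^{a'}(t_*)$ for some diffeomorphism $F$ and some $t_*>0$. Kotschwar's backward uniqueness theorem [K3] states that complete Ricci flows of bounded curvature which agree at the final time agree throughout. Apply it on $[s,t_*]$ for each $s>0$. It gives $F^*G^a(t)=G^{a'}(t)$ on $(0,t_*]$, and by continuity at $t=0$.

So $F$ is an isometry of $G(0)$, and hence of every $G(t)$. Then (6.1) gives $a=a'$. This proves (2).

For $n>6$, take the product with flat $\mathbb R^{n-6}$. Property (2) persists by uniqueness of the de Rham decomposition. ∎

## 7. Proof of Theorem B

This section is independent of the preceding ones. Following Kotschwar [K1], we couple an ordinary differential equation for the difference of the metrics to a parabolic equation for a difference of curvatures. We iterate a local estimate on shrinking balls, in the spirit of [L]. Integrability of $k$ controls the total loss of radius.

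**Step 1: the curvature scale.** Replace $k$ by
$$1+t^{-1/2}+2\int_0^1\xi\,k(\xi t)\,d\xi.$$
This function is larger, nonincreasing and integrable, and satisfies $k(t/2)\le4k(t)$.

By smoothness and completeness, $d_t(o,x)$ is locally Lipschitz in $t$. We use the Hamilton–Perelman estimate [P, Lemma 8.3(b)]:
$$|\mathrm{Rm}|\le r^{-2}\ \text{ on }B_t(o,r)\cup B_t(x,r)\quad\Longrightarrow\quad\partial_td_t(o,x)\ge-C/r.\tag{7.1}$$
Taking $r^{-1}=2k(1+d_t)$ gives $\partial_td_t\ge-Ck(1+d_t)$. Hence, for each flow,
$$1+d_s\le C(1+d_t)\qquad(0\le s\le t).$$

Fix a large $R$. It follows that $|\mathrm{Rm}|\le CR^2k(t)^2$ on $B_t(o,10R)\times[t/2,t]$, so Shi's local derivative estimates apply. It also follows that all the balls $B_t(o,8R)$ lie in one compact set, on which the flows are smooth up to time zero.

Consequently there is $\delta=\delta(R)>0$ such that each flow satisfies
$$|\nabla^j\mathrm{Rm}|\le r(t)^{-2-j}\ \text{ on its ball }B_t(o,8R),\quad j\le10,\qquad r(t):=\frac c{R\,k(\max\{t,\delta\})}.\tag{7.2}$$
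Here $c\le1$ and all constants below are independent of $R$ and $\delta$.

Let $\theta$ be a small constant and $L$ a large one, chosen in that order in Step 2. Starting from $t_0=0$ and $R_0=R$, put
$$r_i=r(t_i),\qquad t_{i+1}=t_i+\theta r_i^2,\qquad R_{i+1}=R_i-Lr_i.$$
Shorten the last step so that it ends at a prescribed time $t_*$. Since $r_i^2\le\max\{t_i,\delta\}$, we have $r_i\le r_{i+1}\le4r_i$. Therefore
$$\sum_ir_i\le1+\frac4\theta\int_0^{t_*}\frac{dt}{r(t)}\le1+\frac{4R}{\theta c}\int_0^{t_*}k\,dt.$$
So there is $T_0>0$, independent of $R$, such that all $R_i\ge R/2$ whenever $t_*\le T_0$ and $R$ is large.

**Step 2: the induction.** Put $h=g-\tilde g$ and $S=\mathrm{Ric}-\widetilde{\mathrm{Ric}}$. Since $\partial_t\mathrm{Ric}=\Delta_L\mathrm{Ric}$,
$$\partial_th=-2S,\qquad(\partial_t-\Delta_L)S=(\Delta_L-\tilde\Delta_L)\widetilde{\mathrm{Ric}}.\tag{7.3}$$

Rescale parabolically so that $r_i=1$. Let $N_i(x,t)$ be the sum of the spatial $C^{2,1/2}$ norms of $h(t)$ and $S(t)$ on the unit normal coordinate ball of $g(t_i)$ about $x$. In the original scale, and with distances measured by $g$, put
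$$D_i(x)=\frac{R_i-d_{t_i}(o,x)}{r_i}.$$
For a small dimensional constant $\epsilon$, we claim that
$$N_i(x,t_i)\le\epsilon e^{-D_i(x)}\qquad\text{whenever }D_i(x)\ge0.\tag{7.4}$$
This is trivial for $i=0$. Assume it for $i$.

*A priori bounds.* By (7.4), $g(t_i)$ and $\tilde g(t_i)$ are comparable within a factor $2$ on $B:=B_{t_i}(o,R_i+r_i)$. Each point of $B$ is thus joined to $o$ by a curve of length less than $4R$ in both metrics. While that length stays below $8R$, (7.2) controls its rate of change. For small $\theta$, it stays below $8R$ throughout the step. So the curvature bounds at scale $r_i$ hold for both flows on $B\times[t_i,t_{i+1}]$.

Consider a rescaled unit chart centred in $\{D_i\ge0\}$. At time $t_i$, both metrics are bounded in $C^{2,1/2}$ there. Integrating the curvature derivative bounds in time shows that both metrics remain uniformly positive. It also shows that the metrics, their Ricci tensors, and the time derivatives of these remain bounded in $C^{2,1/2}$. In particular,
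$$N^*(x):=\sup_{t_i\le t\le t_{i+1}}N_i(x,t)\le C\qquad\text{if }D_i(x)\ge0.$$

*The local estimate.* Suppose $D_i(x)\ge2$, and work in the chart of radius $2$ about $x$. The right side of the second equation in (7.3) is linear in $(h,\partial h,\partial^2h)$, with coefficients bounded in parabolic $C^{1/2}$. Also $|S|\le C\|h\|_{C^2}$.

By the first equation in (7.3), the parabolic $C^{1/2}$ norm of $(h,\partial h,\partial^2h)$ is at most
$$C\sup_{B_{t_i}(x,2r_i)}\big(N_i(\cdot,t_i)+\theta^{3/4}N^*\big).$$
Apply the local Schauder estimate up to the initial time, whose constant is uniform for time intervals of length at most one. It gives
$$N^*(x)\le C\sup_{B_{t_i}(x,2r_i)}\big(N_i(\cdot,t_i)+\theta^{3/4}N^*\big).$$
The finite number $Z=\sup_{D_i\ge0}e^{D_i}N^*$ therefore satisfies $Z\le C+C\theta^{3/4}Z$. Here the a priori bound covers the region $0\le D_i\le2$. For small $\theta$, we conclude that $Z\le C$.

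*Passing to the next step.* Let $D_{i+1}(x)\ge0$. By (7.1), (7.2) and continuity backwards in time, $d_{t_i}(o,x)\le d_{t_{i+1}}(o,x)+r_i$ when $\theta$ is small. Since $r_i\le r_{i+1}$, this gives
$$D_i(x)\ge D_{i+1}(x)+L-1.$$
Changing to the charts at time $t_{i+1}$ and scale $r_{i+1}\le4r_i$ costs a fixed factor. Thus, for $L\ge10$,
$$N_{i+1}(x,t_{i+1})\le C\sup_{B_{t_i}(x,8r_i)}N^*\le Ce^{-L}e^{-D_{i+1}(x)}.$$
Choosing $L$ large proves (7.4) for $i+1$.

**Step 3: conclusion.** Fix $x\in M$ and $t_*\le T_0$. For large $R$, (7.4) at the final time gives
$$|h|(x,t_*)\le C\exp\big(d_{t_*}(o,x)-R/2\big).$$
Letting $R\to\infty$, we obtain $g=\tilde g$ on $[0,T_0]$.

The hypotheses persist when the flows are restarted at a later time. So the maximal interval on which they agree, which is closed, must be all of $[0,T]$. ∎
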